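\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ve}{\varepsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\osc}{osc}
\numberwithin{equation}{section}

\begin{document}

\title{BV solutions to unstable relaxation systems and their convergence to roll waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study periodic BV solutions of a general $2\times2$ relaxation system whose equilibrium violates the subcharacteristic condition. Examples are the Saint-Venant equations with Froude number above $2$ and the standard second order traffic models. We show that if the period $L$ is short, every datum within a distance $c\sqrt L$ of the equilibrium in BV gives a global entropy solution, which converges, up to translation, to a traveling wave. The limit is a uniform flow or a train of roll waves. These waves have size $O(L)$, so the data may be much larger than the limit. We also show that roll waves do emerge from small disturbances of the uniform flow. To our knowledge, convergence to roll waves was previously known only for scalar equations.
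\end{abstract}

\maketitle

\section{Introduction}

We consider the relaxation system
\begin{equation}\label{sys}
\left\{\begin{aligned}
v_t+f(v,u)_x&=0,\\
u_t+g(v,u)_x&=\ve q(v,u),
\end{aligned}\right.
\qquad x\in\T=\mathbb R/\mathbb Z,
\end{equation}
with smooth $f,g,q$ and initial data
\begin{equation}\label{data}
(v,u)(x,0)=U_0(x).
\end{equation}
We write $U=(v,u)$, $F=(f,g)$ and $G=(0,q)$. By rescaling $x$ and $t$, the parameter $\ve>0$ may be read as the period of the solution measured in relaxation lengths.

We work near a state $U_*=(v_*,u_*)$ and make three assumptions.
\begin{itemize}
\item[(A1)] $q(U_*)=0$ and $q_u(U_*)<0$.
\item[(A2)] Near $U_*$ the matrix $DF$ has eigenvalues $\lambda_1<\lambda_2$. The second family is genuinely nonlinear, and the first is genuinely nonlinear or linearly degenerate.
\item[(A3)] The equilibrium speed $\lambda_e=f_v-f_uq_v/q_u$ satisfies $\lambda_e>\lambda_2$ at $U_*$.
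\end{itemize}
By (A3), the subcharacteristic condition $\lambda_1\le\lambda_e\le\lambda_2$ of \cite{Wh,Liu87} fails and $U_*$ is linearly unstable. The case $\lambda_e<\lambda_1$, with the roles of the families exchanged, follows by the reflection $x\to-x$.

The classical example is the Saint-Venant model of an inclined channel,
\[
f=u,\qquad g=\frac{u^2}{v}+\frac{v^2}{2\,\mathrm{Fr}^2},\qquad q=v-\frac{u|u|}{v^2}.
\]
At $U_*=(1,1)$ the characteristic speeds are $1\pm1/\mathrm{Fr}$ and $\lambda_e=3/2$. Thus (A1)--(A3) hold for every Froude number $\mathrm{Fr}>2$. Dressler \cite{Dr} constructed periodic traveling waves with shocks in this range, known as roll waves. After reflection, the assumptions also cover the Payne--Whitham and Aw--Rascle--Zhang traffic models at their unstable densities. There the same waves are called jamitons \cite{FKNRS,SFKR}.

Simulations indicate that the instability of the uniform flow ends in such waves \cite{FKNRS,RRS}. The rigorous theory for systems concerns their existence \cite{Dr,No07,SFKR}, their persistence for a finite time \cite{No09}, and their spectral stability \cite{JNRYZ}. Jin and Katsoulakis \cite{JK} derived the equation
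\begin{equation}\label{burg}
z_\tau+(z^2/2)_x=z
\end{equation}
as a weakly nonlinear limit, and justified the limit in the presence of artificial viscosity. For \eqref{burg}, Lyberopoulos \cite{Ly} determined the asymptotic sawtooth profiles of periodic solutions. See \cite{FH,Si} for other scalar balance laws. These results do not determine the behavior of the system as $t\to\infty$. Indeed, the rest points of \eqref{burg} form an infinite-dimensional continuum, along which a small perturbation could drift forever.

Global existence is also an issue. The BV theory of balance laws in the large relies on a source that is dissipative, either strongly \cite{DH} or weakly \cite{D06,D13}. Under (A3), the general estimates allow the total variation to grow exponentially and give only a finite life span.

In this paper we settle both questions for short periods. To state the results we describe the traveling waves. By Lemma \ref{coord} below there are coordinates $U=\Phi(a,\xi)$ near $U_*=\Phi(0,0)$, and a speed $s(a)$, such that
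\begin{equation}\label{prof}
\Phi\big(a,\ \ve(x-s(a)t)+\mathrm{const}\big)
\end{equation}
is a smooth solution of \eqref{sys}. It passes through a sonic equilibrium at $\xi=0$. We call \eqref{prof} a \emph{profile}.

Fix $a$ and a nonempty closed set $\Sigma\subset\T$. Put $\xi=0$ on $\Sigma$. On each component $(b,b')$ of $\T\setminus\Sigma$ put
\begin{equation}\label{tooth}
\xi(x)=\ve(x-b)\quad(b<x<x_0),\qquad \xi(x)=\ve(x-b')\quad(x_0<x<b').
\end{equation}
Here $x_0$ is the unique point for which the jump is a shock of speed $s(a)$. We call $W=\Phi(a,\xi(\cdot))$ a \emph{roll wave train} and the intervals $(b,b')$ its \emph{teeth}. The length of its longest tooth is denoted by $\ell(W)$. If $\Sigma=\T$, then $W$ is a uniform flow and $\ell(W)=0$. If $\Sigma$ is a point, then $W$ is Dressler's wave and $\ell(W)=1$.

We use the norm $\|\cdot\|_{BV}=\|\cdot\|_{L^\infty}+TV$ on $\T$.

\begin{theorem}\label{main}
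Assume (A1)--(A3). There are positive constants $\ve_0$, $c_0$ and $C$ with the following property. If $0<\ve\le\ve_0$ and
\[
\delta_0:=\|U_0-U_*\|_{BV}\le c_0\sqrt\ve,
\]
then \eqref{sys}, \eqref{data} has an entropy solution for all $t\ge0$, and
\begin{equation}\label{bv}
\|U(\cdot,t)-U_*\|_{BV}\le C(\delta_0+\ve).
\end{equation}
There is a $C^1$ function $y(t)$ such that the curve $t\mapsto U(\cdot+y(t),t)$, $0\le t<\infty$, has length at most $C(1+\delta_0/\ve)$ in $L^1(\T)$. Its limit is a roll wave train $W$, with some parameter $a_\infty$:
\begin{equation}\label{conv}
\lim_{t\to\infty}\|U(\cdot+y(t),t)-W\|_{L^1(\T)}=0,\qquad \lim_{t\to\infty}\dot y(t)=s(a_\infty).
\end{equation}
\end{theorem}

The solution is the trajectory of the standard $L^1$-Lipschitz flow recalled in Section 2, and it is unique in that sense. Our second theorem shows that the limit has shocks when the uniform flow is disturbed in the unstable direction $R_*=\partial_\xi\Phi(0,0)$.

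\begin{theorem}\label{select}
Assume (A1)--(A3). Let $\phi\in BV(\T)$ have mean zero, with $\phi\not\equiv0$ and $\phi'\le1$ in the sense of measures. Let $\mathcal M\subset\T$ be the set where a primitive of $\phi$ attains its minimum, and let $\ell>0$ be the length of the longest component of $\T\setminus\mathcal M$. Suppose that
\[
\|U_0^\ve-U_*-\ve\phi R_*\|_{BV}=o(\ve)\qquad\text{as }\ve\to0.
\]
Then the limits $W^\ve$ given by Theorem \ref{main} satisfy
\[
\liminf_{\ve\to0}\ell(W^\ve)\ge\ell .
\]
In particular, $W^\ve$ is not uniform for small $\ve$. If $\mathcal M$ is a single point, one tooth of $W^\ve$ fills a fraction $1-o(1)$ of the period.
\end{theorem}

We do not treat long periods or claim a rate in \eqref{conv}. Theorem \ref{select} does not exclude further, very short teeth.

Our approximate solutions consist of profiles separated by fronts. The use of exact nonconstant solutions as building blocks goes back to Liu \cite{Liu79}, who used steady flows away from the sonic state. Our blocks pass smoothly through the sonic state. With this choice, a 2-front produces new waves only at the rate $\ve|\sigma\theta|$, where $\sigma$ is its strength and $\theta$ is its speed relative to the adjacent profile.

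The main step is to show that $\sum|\sigma\theta|$ is integrable in time, and here the instability helps. The speed $\theta$ grows exponentially between interactions, yet it stays bounded. Its time integral is therefore controlled by what is lost at interactions. Losses within the second family are bounded by quadratic functionals of Glimm type \cite{Gl}. Losses caused by the first family are too large, and we remove them by subtracting from $\theta$ a multiple of $a$, which acts as a primitive of the 1-waves. Changing the coupling between families by subtracting a primitive is the idea of Dafermos' redistribution of damping \cite{D06,D13}.

Section 2 contains the basic setup. In Section 3 we construct the approximate solutions and estimate their interactions. In Section 4 we bound the total variation and prove both theorems.

\section{Basic setup}

Throughout, $C$ and $O(\cdot)$ involve constants that depend only on $F$, $G$ and $U_*$. A bar denotes the mean over $\T$, and $[\,\cdot\,]$ denotes the right trace minus the left trace. For the standard facts on conservation laws used below, see \cite{Br,Dbook}.

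Near $U_*$ the system has a strictly convex entropy, and we use it to define entropy solutions. For weak jumps the entropy inequality is equivalent to the Lax condition.

\begin{lemma}\label{coord}
There are smooth coordinates $U=\Phi(a,\xi)$ near $U_*=\Phi(0,0)$ with the following properties, where $s(a)=\lambda_2(\Phi(a,0))$ and $R=\partial_\xi\Phi$.
\begin{itemize}
\item[(i)] $q=0$ and $\partial_\xi q\ne0$ on $\{\xi=0\}$.
\item[(ii)] $(DF-s(a))R=G$. Hence \eqref{prof} solves \eqref{sys}.
\item[(iii)] If $f(U')-f(U)=\Lambda(v'-v)$, then $|a(U')-a(U)|\le C|\Lambda-s(a(U))|\,|U'-U|$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $f_u(U_*)\neq0$, since otherwise $\lambda_e=f_v$ would be an eigenvalue of $DF$. So $(v,f)$ are coordinates. In them the eigenvectors are $(1,\lambda_i)$, and $\{q=0\}$ is a graph $f=f_e(v-v_*)$ of slope $\lambda_e$. Let $s(a)$ be the value of $\lambda_2$ at the point $(v_*+a,f_e(a))$, and define $(a,\eta)$ by
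\[
v=v_*+a+\eta,\qquad f=f_e(a)+s(a)\eta .
\]
These are coordinates because $\lambda_e\ne\lambda_2$. On $\{\eta=0\}$ we have $q=0$ and $q_\eta\neq0$.

The quantity $f-s(a)v$ does not depend on $\eta$. Hence $(DF-s)U_\eta=(0,n)$ for a smooth function $n$. On $\{\eta=0\}$ the vector $U_\eta$ is a 2-eigenvector, so $n=0$ there. Differentiate in $\eta$ and multiply by the left eigenvector $l_2$. This gives $l_2\cdot(0,n_\eta)=(l_2\cdot U_\eta)\,\partial_\eta\lambda_2\ne0$ on $\{\eta=0\}$. Thus $q/n$ is smooth and nonzero. Defining $\xi$ by $\partial_\eta\xi=n/q$ and $\xi|_{\eta=0}=0$, we obtain (i) and (ii).

Under the hypothesis of (iii),
\[
(\Lambda-s(a))(v'-v)=f_e(a')-f_e(a)-s(a)(a'-a)+(s(a')-s(a))\eta'.
\]
The right side is $a'-a$ times a factor close to $(\lambda_e-\lambda_2)(U_*)\ne0$.
\end{proof}

Let $w=(w_1,w_2)$ be Riemann coordinates, so that $\partial/\partial w_i$ is an $i$-eigenvector. We normalize them by $\partial_{w_2}=R_*$ at $U_*$, and by $\partial_{w_1}\lambda_1>0$ if the first family is genuinely nonlinear. Put $G_i=Dw_i\cdot G$ and $\gamma_i=\partial_{w_i}G_i(U_*)$.

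In the coordinates $(v,f)$, the linearized source sends $(\dot v,\dot f)$ to $(0,q_u(\dot f-\lambda_e\dot v))$. Its diagonal entries in the basis $(1,\lambda_i)$ are
\begin{equation}\label{gam}
\gamma_1=q_u\frac{\lambda_e-\lambda_1}{\lambda_2-\lambda_1}<0,\qquad
\gamma_2=q_u\frac{\lambda_2-\lambda_e}{\lambda_2-\lambda_1}>0 .
\end{equation}
By Lemma \ref{coord}(ii),
\begin{equation}\label{rie}
(\lambda_i-s)\,\partial_\xi w_i=G_i .
\end{equation}
Differentiating the equation for $i=2$ with respect to $\xi$ gives the last of the following identities, all at $U_*$:
\begin{equation}\label{base}
\partial_\xi w_1=0,\qquad \partial_{w_2}a=0,\qquad \partial_{w_1}a\ne0,\qquad \partial_\xi\lambda_2=\partial_{w_2}\lambda_2=\gamma_2 .
\end{equation}

Let $H_i(U,\sigma)$ be the $i$-th Hugoniot curve through $U$, parametrized by $\sigma=[w_i]$. Its speed is
\[
\Lambda_i(U,\sigma)=\lambda_i(U)+\tfrac12\sigma\,\partial_{w_i}\lambda_i(U)+O(\sigma^2).
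\]
Let $\psi_i(U,\sigma)$ be the jump of the other coordinate $w_{3-i}$ along the $i$-th Lax curve. It vanishes for rarefactions ($\sigma>0$) and for contact discontinuities. For shocks it is $\sigma^3$ times a smooth function. We write $\sigma_+=\max(\sigma,0)$ in a genuinely nonlinear family, and $\sigma_+=0$ in a linearly degenerate one. The Lax curve and $H_i$ differ by $O(\sigma_+^3)$.

\begin{lemma}\label{class}
Let $W=\Phi(a,\xi(\cdot))$, with $a$ a small constant and $\xi\in BV(\T)$ small. If $W(x-s(a)t)$ is an entropy solution of \eqref{sys}, then $W$ is a roll wave train. Moreover, $\osc\xi=\ve\,\ell(W)$.
\end{lemma}

\begin{proof}
Let $N(\xi)$ be the value of $g-s(a)u$ at $\Phi(a,\xi)$. By Lemma \ref{coord}, $N'=q$, and $0$ is a nondegenerate critical point of $N$. The first equation of \eqref{sys} holds identically, and the second is
\[
\frac{d}{dx}N(\xi)=\ve N'(\xi).
\]
Thus $N(\xi(x))$ is Lipschitz, and the set $\Sigma=\{N(\xi)=N(0)\}$ is closed. Both traces of $\xi$ vanish on $\Sigma$.

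Off $\Sigma$, the value of $N(\xi)$ leaves two choices for $\xi$, of opposite signs. Since $\xi\in BV$, its jumps are locally finite there, and $\xi'=\ve$ between them. The Lax condition allows only jumps from positive to negative values. So $\xi$ has at most one jump on any interval disjoint from $\Sigma$. If $\Sigma$ were empty, $\xi$ would have no jump and would increase around the circle, which is impossible. On a component $(b,b')$ of $\T\setminus\Sigma$, the function $\xi$ tends to zero at both ends, so it has exactly one jump. This is \eqref{tooth}.

The point $x_0$ solves $N(\ve(x_0-b))=N(\ve(x_0-b'))$. It is unique, and both $x_0-b$ and $b'-x_0$ increase with $b'-b$. The maximum and the minimum of $\xi$ are therefore attained on the longest tooth.
\end{proof}

Finally, we recall a result of Colombo and Guerra \cite[Theorem 1.2]{CG}. For data in $U_*+L^1(\mathbb R)$ of small total variation, operator splitting converges on a fixed time interval to a flow $\mathcal P_t$ of entropy solutions. This flow is Lipschitz in $L^1$ and satisfies
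\begin{equation}\label{tangent}
\|\mathcal P_tU-S_tU-t\ve G(U)\|_{L^1}=o(t)\qquad\text{as }t\to0,
\end{equation}
where $S_t$ is the standard Riemann semigroup of the homogeneous system. By finite speed of propagation, $\mathcal P_t$ also acts on periodic data. We use this result only to identify our solution.

\section{Approximate solutions and interaction estimates}

\subsection{The algorithm}

Fix a small time step $h$. The approximate solution $U^h$ consists of profiles separated by finitely many \emph{fronts}, each assigned to a family. Exactly one profile takes a given state at a given point $(x,t)$.

For an $i$-front with traces $U^\pm$, we define its \emph{strength} and its \emph{residual} by
\[
\sigma=[w_i],\qquad \rho=[w_{3-i}]-\psi_i(U^-,\sigma).
\]
Fronts of zero strength are allowed. The construction has three rules.

\smallskip\noindent\emph{Resolution.} At the times $nh$, each jump is replaced by the 1-wave and the 2-wave of its Lax solution. Rarefactions are split into fronts of strength at most $h^2$. Between consecutive new fronts we insert the profile through the intermediate state. All residuals are then zero.

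\smallskip\noindent\emph{Motion.} An $i$-front moves by the ordinary differential equation $\dot x=\Lambda_i(U^-,\sigma)$. The traces are read from the two adjacent profiles.

\smallskip\noindent\emph{Interaction.} Two adjacent fronts interact when they are at the same point and the left one is at least as fast as the right one. If they are of the same family, they \emph{merge} into one front, whose strength is the sum of theirs. Otherwise they \emph{cross}. In that case we insert between them the profile through the state for which each front keeps its jump $[w]$. Simultaneous interactions are processed one pair at a time.

\smallskip
To start, divide $\T$ into intervals of length at most $h$. On each, take the profile through the value of $U_0$ at the left endpoint, and then resolve the jumps.

No front is created during a step, and for small $h$ a given pair crosses at most once in a step. So there are finitely many interactions in each step. The scheme is defined as long as $U^h$ stays near $U_*$, and it is continuous in time with values in $L^1$.

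To each front we attach an \emph{error} $e\ge|\rho|$, which is reset to zero at each resolution. Between interactions, $\dot e=|\dot\sigma|+|\dot\rho|$. At a crossing, $e$ increases by the absolute change of $\rho$. At a merger of $\alpha$ and $\beta$,
\[
e=e_\alpha+e_\beta+|\rho-\rho_\alpha-\rho_\beta|.
\]
Let $E(t)$ be the total error produced up to time $t$, and $E_2(t)$ the part produced on 2-fronts.

For a 2-front put
\[
\theta=\Theta(U^-,\sigma),\qquad \Theta(U,\sigma)=\Lambda_2(U,\sigma)-s(a(U)).
\]
With $\sum_i$ denoting a sum over the $i$-fronts, we set
\begin{gather*}
V_i=\sum\nolimits_i|\sigma|,\qquad V=V_1+V_2,\qquad P=\sum\nolimits_2|\sigma\theta|,\\
\cD=V_1+P,\qquad r=\sum(|\rho|+\sigma_+^2).
\end{gather*}
Initially $V(0)\le C(\delta_0+\ve)$.

Let $\delta=K(\delta_0+\ve)$, where $K\ge1$ will be fixed in Section 4.4, and let $\mu=\delta^2/\ve$. Then $\ve\le\delta\le\mu$. For fixed $K$, the number $\mu$ is as small as we wish if $c_0$ and $\ve_0$ are small. Until Section 4.4 we assume that $\mu$ is small and that
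\begin{equation}\label{ansatz}
\|U^h-U_*\|_{L^\infty}+V+E\le\delta\qquad\text{on }[0,T].
\end{equation}
The constants $C$ are independent of $K$, $T$, $h$ and $\ve$. The symbol $o(1)$ refers to $h\to0$, with $\ve$ fixed and $T$ bounded. Time integrals are over $[0,T]$, and we put
\[
I=\ve\int\cD\,dt .
\]

\subsection{Local estimates}

Write $j=|\sigma|+|\rho|$.

\begin{lemma}\label{local}
\begin{itemize}
\item[(a)] Between interactions, a 1-front satisfies
\[
\dot\sigma=\ve\gamma_1\sigma+O(\ve)(\delta|\sigma|+|\rho|),\qquad \dot e\le C\ve j .
\]
\item[(b)] Between interactions, a 2-front satisfies
\[
|[a]|+\ve^{-1}\dot e\le C(|\sigma\theta|+|\rho|+\sigma_+^2),\qquad
\dot\theta=\ve(\gamma_2+O(\delta))\theta+O(\dot e).
\]
\item[(c)] An interaction of $\alpha$ and $\beta$ produces an error at most $C\delta j_\alpha j_\beta$. Mergers in a linearly degenerate family produce none.
\item[(d)] Before splitting, the resolution of an $i$-front gives an $i$-wave of strength $\sigma+O(\delta|\rho|)$ and a wave of the other family of strength $O(|\rho|)$.
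\item[(e)] Every front satisfies $\sigma_+\le h^2+Ce$. If two rarefaction fronts merge, with $\alpha$ on the left, then $\sigma_\alpha+\sigma_\beta\le Ce_\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
Along a front, any smooth function $\chi$ of the state satisfies
\begin{equation}\label{trace}
\frac d{dt}\chi(U^\pm)=\ve\big(\dot x-s(a^\pm)\big)\,\partial_\xi\chi(U^\pm).
\end{equation}
For a 1-front, \eqref{rie} gives
\[
\dot\sigma=\ve[G_1]+\ve[(\dot x-\lambda_1)\partial_\xi w_1].
\]
On both sides of the front, $\dot x-\lambda_1=O(j)$ and $\partial_\xi w_1=O(\delta)$. Also $[G_1]=\gamma_1\sigma+O(\delta|\sigma|+|\rho|)$. Finally, \eqref{trace} gives $\frac d{dt}[w]=O(\ve j)$ and $\frac d{dt}\psi_1=O(\ve j)$. This proves (a).

For a 2-front, $U^+=H_2(U^-,\sigma)+O(|\rho|+\sigma_+^3)$. The bound on $[a]$ follows from Lemma \ref{coord}(iii). By \eqref{trace},
\[
\frac d{dt}[w]=\ve\theta\,[\partial_\xi w]-\ve[s(a)]\,\partial_\xi w(U^+),\qquad \frac d{dt}U^-=O(\ve|\theta|).
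\]
Since $D_U\psi_2=O(|\sigma|^3)$, this gives the bound on $\dot e$. Moreover $\dot\theta=\ve\theta\,\partial_\xi\Theta+\dot\sigma\,\partial_\sigma\Theta$, and $\partial_\xi\Theta(U_*,0)=\gamma_2$ by \eqref{base}. This proves (b).

At a crossing, only the left state of $\alpha$ changes in the definition of $\rho_\alpha$. So $\rho_\alpha$ changes by $O(|\sigma_\alpha|^3j_\beta)$, and likewise for $\beta$. At a merger with $\alpha$ on the left,
\[
\rho-\rho_\alpha-\rho_\beta=\psi_i(U_\alpha^-,\sigma_\alpha)+\psi_i(U_\beta^-,\sigma_\beta)-\psi_i(U_\alpha^-,\sigma_\alpha+\sigma_\beta).
\]
This is $O(\delta j_\alpha j_\beta)$, because $\partial_\sigma^2\psi_i=O(|\sigma|)$. Hence (c) holds.

The Lax strengths are a $C^1$ function of $[w]$, with derivative $\mathrm{Id}+O(\delta)$. When $\rho=0$ they are $\sigma$ and $0$. This gives (d).

Let two rarefaction $i$-fronts merge, and put $\kappa=\partial_{w_i}\lambda_i(U_*)>0$. Then
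\[
0\ge\dot x_\beta-\dot x_\alpha=\big(\tfrac\kappa2+O(\delta)\big)(\sigma_\alpha+\sigma_\beta)+O(|\rho_\alpha|).
\]
This is the second claim of (e). In any other merger, $\sigma_+$ is at most that of one of the incoming fronts. Between interactions $\dot\sigma\le\dot e$. The first claim follows by induction over the step.
\end{proof}

By (e), $r\le C\sum e+\delta h^2$. During a step, $\sum e$ is at most the increase of $E$ in that step. Therefore
\begin{equation}\label{r}
\int r\,dt\le ChE+\delta h^2T=o(1).
\end{equation}
The profiles are exact solutions. At the fronts, the total defect in the Rankine--Hugoniot conditions and in the entropy inequality is at most $Cr(t)$.

Apart from mergers and splitting, the strengths change by at most $CE$ in total, counting newly created waves. Let $Y$ be the total cancellation, that is, the sum of $|\sigma_\alpha|+|\sigma_\beta|-|\sigma_\alpha+\sigma_\beta|$ over all mergers. Then
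\begin{equation}\label{V}
V(T)+Y\le V(0)+CE\le C\delta .
\end{equation}

\subsection{Total amount of interaction}

Let $X$ be the sum of $j_\alpha j_\beta$ over all crossings in $[0,T]$. Let $Z$ be the same sum over all mergers in genuinely nonlinear families.

\begin{lemma}\label{inter}
We have
\begin{equation}\label{pair}
\sum_{\rm interactions}(e_\alpha j_\beta+e_\beta j_\alpha)\le C\delta^2,
\end{equation}
and
\begin{equation}\label{XZ}
Z\le C\delta^2,\qquad X\le C\delta^2+C\delta I/\ve .
\end{equation}
\end{lemma}

\begin{proof}
Consider one step. Let $n_\alpha\ge j_\alpha$ be $e_\alpha$ plus the absolute strengths, at the beginning of the step, of the fronts that have merged to form $\alpha$. Both $n$ and $e$ are nondecreasing along a front, and they at least add at mergers. We may regard them as masses of particles that stay attached to the fronts. Two such particles meet at most once during the step. The contribution of the step to \eqref{pair} is thus at most $(\sum e)(\sum n)$, evaluated at its end. Since $\sum n\le2\delta$, summing over the steps gives the bound $2\delta E\le2\delta^2$.

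By \eqref{pair}, in proving \eqref{XZ} we may replace $j_\alpha j_\beta$ by $|\sigma_\alpha\sigma_\beta|$. Mergers of two rarefaction fronts contribute $O(\delta^2)$, by Lemma \ref{local}(e) and \eqref{pair}. Mergers with opposite signs contribute at most $\delta Y$. For two shocks, consider
\[
\sum_{\sigma<0}\sigma^2\in[0,\delta^2].
\]
Such a merger increases this sum by $2|\sigma_\alpha\sigma_\beta|$. Shocks are never split, so its total decrease is at most $C\delta(Y+E)$. Hence $Z\le C\delta^2$.

For a 2-front $\alpha$ and a 1-front $\beta$, let $d_{\alpha\beta}\in[0,1]$ be the length of the arc from $\alpha$ rightwards to $\beta$. Consider
\[
\sum|\sigma_\alpha\sigma_\beta|\,d_{\alpha\beta}\in[0,\delta^2].
\]
At a crossing, $d_{\alpha\beta}$ jumps from $0$ to $1$, so the sum increases by $|\sigma_\alpha\sigma_\beta|$. The motion of the fronts decreases it at a rate at most $CV_1V_2$. Changes of strength decrease it by at most $C\delta(Y+E)$ in total. Thus $X\le C\delta^2+C\delta\int V_1\,dt$.
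\end{proof}

Combining Lemma \ref{local}(a)--(c) with \eqref{r} and \eqref{XZ}, we obtain
\begin{equation}\label{E}
E_2\le C\Big(\ve\int P\,dt+\delta^3+\mu I\Big)+o(1),\qquad E\le C(I+\delta^3)+o(1).
\end{equation}

\section{Bounds on the total variation and long time behavior}

\subsection{Mean values}

The function $a(U^h)$ is piecewise constant in $x$. Let $\bar a(t)$ be its mean, and put
\[
c^h(t)=s(\bar a(t)),\qquad p=\partial_tU^h+c^h\partial_xU^h .
\]
Away from the fronts, $p=\ve(c^h-s(a))R$. On a front, $p$ has the mass $(c^h-\dot x)[U]$, and on a 2-front $|c^h-\dot x|\le|\theta|+C\osc a$. Let $\|p\|$ denote the total mass of $|p|$ at a given time. By Lemma \ref{local}(b),
\begin{equation}\label{p}
\osc a+\|p\|\le C(\cD+r).
\end{equation}

\begin{lemma}\label{mean}
For $0\le t\le T$,
\begin{equation}\label{Ubar}
|\overline{U^h}(t)-U_*|\le C\big(|\overline{U^h}(0)-U_*|+\delta^2\big)+o(1).
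\end{equation}
Moreover,
\begin{equation}\label{abar}
\int|\dot{\bar a}|\,dt\le C\delta+C\delta I/\ve+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $M(t)$ be the mean of $q(U^h)$. Then
\[
\frac d{dt}\overline{U^h}=\ve\,(0,M)+O(r),\qquad M=Dq(U_*)(\overline{U^h}-U_*)+O(\delta^2).
\]
Since $q_u(U_*)<0$, these relations and \eqref{r} give \eqref{Ubar}.

For a smooth $\chi$, the measure $(\partial_t+c^h\partial_x)\chi(U^h)$ differs from $D\chi(U_*)p$ by at most $C\delta|p|$. Integrating over $\T$ gives
\[
\frac d{dt}\overline{\chi(U^h)}=\ve\chi_u(U_*)M+O(\delta\cD+r).
\]
Take $\chi=q$. As $q_u(U_*)<0$ and $|M(0)|\le C\delta$, we find
\[
\ve\int|M|\,dt\le C\delta+C\delta\int\cD\,dt+o(1).
\]
Now take $\chi=a$ to obtain \eqref{abar}.
\end{proof}

\subsection{Correction of the relative speed}

When a 2-front crosses a 1-front $\beta$, its relative speed $\theta$ changes by an amount of order $\sigma_\beta$. We cancel this change to leading order. By \eqref{base} there is a constant $k$ such that
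\begin{equation}\label{k}
\widetilde\Theta(U,\sigma)=\Theta(U,\sigma)-k\,a(U)\qquad\text{satisfies}\qquad\partial_{w_1}\widetilde\Theta(U_*,0)=0 .
\end{equation}
To preserve the exponential growth of $\theta$, we also add a function of time. Let $A$ solve the backward problem
\[
\dot A=\ve\gamma_2(A-\bar a),\qquad A(T)=\bar a(T).
\]
Then
\[
A(t)-\bar a(t)=\int_t^Te^{-\ve\gamma_2(t'-t)}\dot{\bar a}(t')\,dt'.
\]
Also $A(t)$ is an average of values of $\bar a$. Hence
\begin{equation}\label{A}
|A|\le C\delta,\qquad \ve\gamma_2\int|A-\bar a|\,dt\le\int|\dot{\bar a}|\,dt .
\end{equation}
For each 2-front we define
\[
\tilde\theta=\widetilde\Theta(U^-,\sigma)+kA=\theta-k(a^--A)=O(\delta),
\]
and we put $\widetilde P=\sum_2|\sigma\tilde\theta|\le C\delta^2$.

\begin{lemma}\label{key}
We have $\displaystyle\ve\int P\,dt\le C(\delta^2+\mu I)+o(1)$.
\end{lemma}

\begin{proof}
We bound each change of $\widetilde P$ from below.

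\emph{Motion.} The trace $a^-$ is constant between interactions. By Lemma \ref{local}(b) and the equation for $A$,
\[
\frac{d\tilde\theta}{dt}=\ve\gamma_2\tilde\theta+\ve\gamma_2k(a^--\bar a)+O(\ve\delta|\theta|+\dot e).
\]
With \eqref{p}, this gives
\begin{equation}\label{grow}
\frac{d\widetilde P}{dt}\ge\ve\gamma_2\widetilde P-C\ve\delta(\cD+r)-C\delta\sum\nolimits_2\dot e .
\end{equation}

\emph{Crossings.} Let the 2-front $\alpha$ cross the 1-front $\beta$. The strength $\sigma_\alpha$ is unchanged, and the left state of $\alpha$ moves by $[w]_\beta$. By \eqref{k}, $\tilde\theta_\alpha$ changes by $O(\delta|\sigma_\beta|+|\rho_\beta|)$. By Lemma \ref{inter}, the total loss in $\widetilde P$ is at most
\[
C\delta X+C\delta^2\le C(\delta^2+\mu I).
\]

\emph{Mergers.} Let the 2-fronts $\alpha$ and $\beta$ merge, with $\alpha$ on the left. The outgoing front satisfies $|\tilde\theta-\tilde\theta_\alpha|\le C|\sigma_\beta|$ and $|\tilde\theta-\tilde\theta_\beta|\le Cj_\alpha$. Hence
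\[
|\sigma_\alpha\tilde\theta_\alpha|+|\sigma_\beta\tilde\theta_\beta|\le(|\sigma_\alpha|+|\sigma_\beta|)|\tilde\theta|+Cj_\alpha j_\beta .
\]
The total loss is at most $C(\delta Y+Z)\le C\delta^2$.

\emph{Resolutions.} Resolving a 2-front moves its strength and its left state by $O(|\rho|)$, which costs $O(\delta|\rho|)$. Splitting a rarefaction of strength $\sigma$ costs $O(\sigma^2)$. The 2-fronts that issue from 1-fronts only increase $\widetilde P$. By Lemma \ref{local}(d),(e), one resolution costs at most $C\delta(\sum e+h^2)$. The total is at most $C\delta E+o(1)$.

We now integrate \eqref{grow}, using $0\le\widetilde P\le C\delta^2$, $E\le\delta$ and $\delta\le\mu$. This gives
\[
\ve\int\widetilde P\,dt\le C(\delta^2+\mu I)+o(1).
\]
Finally, $P\le\widetilde P+C\delta(\osc a+|A-\bar a|)$. The lemma follows from \eqref{p}, \eqref{abar} and \eqref{A}.
\end{proof}

\subsection{Main estimate}

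\begin{lemma}\label{est}
Under \eqref{ansatz}, if $\mu$ is small enough,
\begin{equation}\label{mainest}
I+E(T)+\sup_{[0,T]}V_1\le C\big(V_1(0)+\delta^2\big)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{local}(a) and \eqref{gam}, between interactions
\[
\dot V_1\le-\tfrac12\ve|\gamma_1|V_1+C\ve r .
\]
Interactions do not increase $V_1$. By Lemma \ref{local}(d), resolutions increase it by at most $C(E_2+\delta E)$ in total. Using \eqref{E} and Lemma \ref{key}, we obtain
\[
\sup V_1+\ve\int V_1\,dt\le C\big(V_1(0)+\delta^2+\mu I\big)+o(1).
\]
Add the estimate of Lemma \ref{key}, and absorb the term $C\mu I$ on the left. The bound on $E$ then follows from \eqref{E}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first justify \eqref{ansatz}. Let $\mathcal N$ denote its left side. We have $TV\,U^h\le C(V+E+\ve)$. So \eqref{V}, \eqref{Ubar} and \eqref{mainest} show that
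\[
\mathcal N\le C_0(\delta_0+\ve+\delta^2)+o(1)
\]
as long as \eqref{ansatz} holds, with $C_0$ independent of $K$. We may take $C_0\ge1$ so large that this bound also holds initially. The quantity $\mathcal N$ is continuous between events. One interaction or one resolution multiplies it by at most a constant $C_1\ge1$.

Take $K=4C_0C_1$. Then choose $c_0$ and $\ve_0$ so that $\mu$ is small and $\delta^2\le\delta_0+\ve$. For any fixed $T$ and all small $h$, we get
\[
\mathcal N\le3C_0(\delta_0+\ve)<\delta/C_1 .
\]
By continuation, \eqref{ansatz} holds on all of $[0,T]$.

The functions $U^h$ are uniformly bounded in BV and uniformly Lipschitz in time with values in $L^1$. By Helly's theorem and a diagonal argument, a subsequence converges in $L^1(\T)$, locally uniformly in $t\ge0$. The limit $U$ satisfies \eqref{bv}. By \eqref{r}, it is an entropy solution of \eqref{sys}, \eqref{data}.

To identify $U$, consider a time $t$ at which the fronts are separated. Up to $o(\tau)$ in $L^1$, the function $S_\tau U^h(t)$ is given by the Lax solutions near the jumps and by $U^h-\tau F(U^h)_x$ elsewhere \cite[Section 9.2]{Br}. With \eqref{tangent}, this gives
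\[
\limsup_{\tau\to0+}\tau^{-1}\|U^h(t+\tau)-\mathcal P_\tau U^h(t)\|_{L^1}\le Cr(t).
\]
The error formula for Lipschitz flows \cite[Theorem 2.9]{Br} and \eqref{r} show that $U(t+\tau)=\mathcal P_\tau U(t)$ for all $t$ and all small $\tau$. In particular, the whole family $U^h$ converges.

We turn to the long time behavior. Define
\[
y(t)=\int_0^ts\big(\overline{a(U)}(t')\big)\,dt',\qquad W_t=U(\cdot+y(t),t).
\]
The speeds $c^h$ converge locally uniformly to $\dot y$. By \eqref{p} and \eqref{mainest},
\[
\int_0^T(\|p\|+\osc a)\,dt\le C\delta/\ve+o(1),
\]
with $C$ independent of $T$. The integral of $\|p\|$ bounds the length in $L^1$ of the curve $U^h(\cdot+\int_0^tc^h,t)$, and length is lower semicontinuous. Letting $h\to0$ and then $T\to\infty$, we find that $t\mapsto W_t$ has length at most $C\delta/\ve$, and that
\begin{equation}\label{aint}
\int_0^\infty\big\|a(W_t)-\overline{a(W_t)}\big\|_{L^1}\,dt<\infty .
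\end{equation}

Thus $W_t$ converges in $L^1$ to a function $W\in BV$. By \eqref{aint}, $a(W)$ is a constant $a_\infty$, and so $\dot y\to s(a_\infty)$. For bounded $\tau$,
\[
U(x+y(t),t+\tau)\to W(x-s(a_\infty)\tau)\qquad\text{in }L^1\text{ as }t\to\infty .
\]
A bounded $L^1$ limit of entropy solutions is an entropy solution. By Lemma \ref{class}, $W$ is a roll wave train. \qed

\subsection{Proof of Theorem \ref{select}}

Now $\delta=O(\ve)$. In this proof, $o(\ve)$ denotes a bound as $\ve\to0$ that is uniform in $x$, $t\le T$ and $T$, and that holds once $h$ is small in terms of $\ve$ and $T$.

\smallskip\noindent\emph{Step 1: one-sided bounds.}
In the BV norm, $a(U_0^\ve)=o(\ve)$ and $\xi(U_0^\ve)=\ve\phi+o(\ve)$. At an initial jump of $U^h$, $[a]$ is the increment of $a(U_0^\ve)$ over a mesh interval. Likewise, $[\xi]$ is the increment of $\xi(U_0^\ve)$ minus $\ve$ times the length of that interval. Since $\phi'\le1$, both $V_1$ and $V_2^+:=\sum_2\sigma_+$ are $o(\ve)$ at $t=0$.

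Mergers do not increase $V_2^+$. So Lemma \ref{est} gives
\[
E+V_1+V_2^+=o(\ve)
\]
at all times. Also $P=O(\ve^2)$. Then \eqref{p} and \eqref{Ubar} yield $a(U^h)=o(\ve)$. For $x_1<x_2\le x_1+1$, we obtain
\begin{equation}\label{one}
\xi(x_2)-\xi(x_1)=\ve(x_2-x_1)+\sum\sigma+o(\ve)\le\ve(x_2-x_1)+o(\ve),
\end{equation}
where the sum runs over the 2-fronts between the two points. The exact solution inherits the bound on $a$ and the inequality in \eqref{one}.

\smallskip\noindent\emph{Step 2: formation of a steep drop.}
Let $l_2$ be the left 2-eigenvector at $U_*$, with $l_2\cdot R_*=1$. Put
\[
z^\ve(x,\tau)=\ve^{-1}l_2\cdot\big(U(x+\lambda_2(U_*)t,t)-U_*\big),\qquad\tau=\ve\gamma_2t .
\]
By Step 1, $U=U_*+\xi R_*+o(\ve)$, so $z^\ve=\xi/\ve+o(1)$. By \eqref{base}, the nonlinear part of $l_2\cdot F(U)$ is $\frac12\gamma_2\xi^2+o(\ve^2)$, and its total variation is $O(\ve^2)$. Also $l_2\cdot G=\gamma_2\xi+o(\ve)$.

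Therefore $z^\ve$ is bounded in BV and Lipschitz in $\tau$ with values in $L^1$, uniformly in $\ve$. Every limit $z$ solves \eqref{burg} with datum $\phi$. By \eqref{one} it satisfies $z_x\le1$, so it is the unique entropy solution.

We recall the behavior of this solution, which is due to Lyberopoulos \cite{Ly}. The function $e^{-\tau}z$ solves Burgers' equation in the time $e^\tau-1$. By the Lax--Oleinik formula,
\[
z(x,\tau)=\frac{x-x_\tau}{1-e^{-\tau}},\qquad\text{where }x_\tau\text{ minimizes }\ x'\mapsto\int_0^{x'}\phi+\frac{(x-x')^2}{2(e^\tau-1)} .
\]
As $\tau\to\infty$, the point $x_\tau$ tends to the point of $\mathcal M$ nearest to $x$, whenever that point is unique. So the limit of $z$ has slope $1$ on the longest component of $\T\setminus\mathcal M$, with a downward jump of size $\ell$ at its midpoint.

Fix $0<\beta<\ell/7$. Take $\tau$ large, then $\ve$ small, and then $h$ small. At time $t_0=\tau/(\ve\gamma_2)$, there is an interval of length at most $\beta$ across which $\xi(U^h)$ drops by at least $\ve(\ell-2\beta)$.

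\smallskip\noindent\emph{Step 3: the drop persists.}
Follow the leftmost and the rightmost 2-fronts of this interval for $t\ge t_0$. At a merger, continue along the merged front. At a resolution, continue along the leftmost, respectively the rightmost, outgoing 2-front.

Let $d(t)$ be the distance between these two end fronts. Let $-m(t)$ be the sum of the strengths of the 2-fronts between them, end fronts included. Let $V^+_{\rm out}(t)$ be the sum of $\sigma_+$ over all other 2-fronts.

If an end front merges with an outside front of strength $\sigma$, then $m-V^+_{\rm out}$ changes by $\sigma_+-\sigma\ge0$. No other merger decreases this quantity, and its remaining changes add up to at most $CE$. By Step 1 and \eqref{one}, as long as $d\le\beta$,
\[
m(t)\ge m(t_0)-o(\ve)\ge\ve(\ell-3\beta).
\]

By \eqref{base}, a 2-front has the speed
\[
\lambda_2(U_*)+\gamma_2(\xi^-+\sigma/2)+o(\ve).
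\]
If the end fronts are distinct, \eqref{one} and $V_2^+=o(\ve)$ give
\[
\dot d=\gamma_2\Big(\ve d+\tfrac12\sigma_{\rm left}+\sum_{\rm inner}\sigma+\tfrac12\sigma_{\rm right}\Big)+o(\ve)\le\gamma_2\big(\ve d-\tfrac12m\big)+o(\ve).
\]
The right side is negative when $d\le\beta$, because $5\beta<\ell$. Hence $d\le\beta$ for all $t\in[t_0,T]$. Across this group of fronts, $\xi$ drops by at least $\ve(\ell-4\beta)-o(\ve)$.

Consider the two intervals of length $\beta$ adjacent to the group. By \eqref{one}, every value of $\xi$ on the left one exceeds every value on the right one by at least $\ve(\ell-7\beta)$. The existence of two such intervals is preserved by translations and by $L^1$ limits on $\T$. Letting $h\to0$ and then $t\to\infty$, we find
\[
\osc\xi(W^\ve)\ge\ve(\ell-7\beta).
\]
By Lemma \ref{class}, $\ell(W^\ve)\ge\ell-7\beta$ for all small $\ve$. Since $\beta$ is arbitrary, the proof is complete. \qed

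\end{document}
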